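\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathrm V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Orders of torsion units without solvability]{Orders of torsion units without solvability, and the Prime Graph Question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertweck proved that, for a finite solvable group $G$, every torsion unit of augmentation one in $\Z G$ has a nonzero partial augmentation at a group element of the same order. We show that this holds for the units of order $n$ over \emph{all} finite groups if and only if $n=p^a$ or $n=p^aq$ with $p,q$ prime. The positive half is part of a theorem that also contains Hertweck's. It answers the Prime Graph Question affirmatively for every finite group, and its proof gives the Zassenhaus conjecture for all units of prime order. The negative half answers the Kimmerle Problem in the negative.
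\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite group and $\V(\Z G)$ the group of units of augmentation one in $\Z G$. For $a=\sum a_gg\in\Z G$ and $S\subseteq G$, put $\eps_S(a)=\sum_{g\in S}a_g$. When $S$ is the conjugacy class of $g$, this is the \emph{partial augmentation} $\eps_g(a)$. We write $|g|$ for the order of $g$ and $\sim$ for conjugacy. A torsion unit $u\in\V(\Z G)$ has \emph{property} (H) if
\[
 \eps_g(u)\neq0\quad\text{for some $g\in G$ with }|g|=|u|.
\]
Hertweck \cite{H1} proved that all torsion units have (H) when $G$ is solvable. For these groups this solves the \emph{Spectrum Problem} \cite[Problem 8]{S}, which asks whether the order of every torsion unit in $\V(\Z G)$ is the order of an element of $G$. The case of orders $pq$, with $p\ne q$ prime, is Kimmerle's \emph{Prime Graph Question} \cite{K}.

\subsection*{Previous results}
To my knowledge, the best results beyond solvable groups are the following.
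\begin{itemize}
\item Units of prime power order have (H), by Cohn and Livingstone \cite{CL}.
\item Kimmerle and Konovalov \cite{KK} observed that Hertweck's argument lifts (H) through solvable normal subgroups. They solved the Spectrum Problem for Frobenius groups and reduced the Prime Graph Question to almost simple groups.
\item B\"achle and Margolis \cite{BM} answered the Prime Graph Question for alternating and symmetric groups. Caicedo and Margolis \cite{CM} settled the order $pq$ when a Sylow $p$-subgroup has order $p$. Eisele and Margolis \cite{EM3} obtained further cases from blocks with Klein four or dihedral defect groups. The general question has remained open; see \cite{V} for recent work.
\item Eisele and Margolis \cite{EM2} proved that units of order $p$ are conjugate in $\Q G$ to group elements when a Sylow $p$-subgroup has order $p$.
\end{itemize}
The Zassenhaus conjecture, that every torsion unit of $\V(\Z G)$ is conjugate in $\Q G$ to a group element, has metabelian counterexamples \cite{EM1}. These left open the \emph{Kimmerle Problem}, which asks only for conjugacy in $\Q H$ for some finite group $H\geq G$. By \cite{MR1}, this problem is equivalent to the generalized Bovdi problem \cite[Problem 44]{S}. See \cite{MR2} for a survey.

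\subsection*{New results}
Call a positive integer \emph{thin} if it equals $p^a$ or $p^aq$ for distinct primes $p,q$ and some $a\geq0$.

\begin{thm}\label{A}
Let $G$ be any finite group and let $u\in\V(\Z G)$ have finite order $n$. Suppose that $G$ has a normal subgroup $N$ such that
\begin{enumerate}
\item the order of each composition factor of $N$ is divisible by at most one prime divisor of $n$, and
\item the image of $u$ in $\V(\Z[G/N])$ has thin order.
\end{enumerate}
Then $u$ has property {\rm(H)}.
\end{thm}

Condition (1) holds whenever $N$ is solvable, so $N=G$ recovers Hertweck's theorem. The choice $N=1$ removes every hypothesis on $G$ when $n$ is thin. This cannot be done for any other $n$.

\begin{thm}\label{B}
If $n$ is not thin, there are a finite symmetric group $G$ and a unit $u\in\V(\Z G)$ of order $n$ such that $\eps_g(u)=0$ for every $g\in G$ of order $n$.
\end{thm}

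\begin{cor}\label{C}
Let $G$ be any finite group and let $p\neq q$ be primes.
\begin{enumerate}
\item If $\V(\Z G)$ has an element of order $p^aq$, then so does $G$. In particular, the Prime Graph Question has a positive answer.
\item Every unit of prime order in $\V(\Z G)$ is conjugate in $\Q G$ to an element of $G$.
\item The Spectrum Problem has a positive answer for all the groups $\mathrm{PSL}_2(r)$ and all the Suzuki groups $\mathrm{Sz}(r)$.
\end{enumerate}
\end{cor}

\begin{cor}\label{D}
The Kimmerle Problem has a negative answer. The Zassenhaus conjecture fails for all sufficiently large symmetric and alternating groups.
\end{cor}

The groups in Theorem~\ref{B} do contain elements of order $n$, so the Spectrum Problem for orders that are not thin remains open in general. The proofs use neither the classification of finite simple groups nor computer calculations.

\subsection*{Standard facts}
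Let $u\in\V(\Z G)$ have order $n$. We use the following.
\begin{itemize}
\item[(F1)] If $u\ne1$, then $\eps_1(u)=0$ (Berman--Higman; \cite[(1.4)]{S}).
\item[(F2)] If $\eps_g(u)\ne0$, then $g^n=1$ \cite[Theorem 2.3]{H2}.
\item[(F3)] If all partial augmentations of all powers of $u$ are nonnegative, then $u$ is conjugate in $\Q G$ to an element of $G$ \cite[Theorem 2.5]{MRSW}.
\item[(F4)] If $p$ is prime and $S=\{g\in G:g^{p^i}=1\}$, then $\eps_S(u)\equiv\eps_1(u^{p^i})\pmod p$ (see \cite[\S1]{MR1}).
\end{itemize}
We write $\Z_p$ for the $p$-adic integers. A lattice is a module that is free of finite rank over $\Z_p$. The fixed points of a group $H$ in a module $X$ are denoted $X^H$.

\section{Two lemmas on lattices}

The first lemma is the vanishing argument used in \cite[Proposition 2]{H1}.

\begin{lemma}\label{vanish}
Let $\langle\gamma\rangle$ be a finite cyclic group with a subgroup $Z$ of order $p$. If a $\Z_p\langle\gamma\rangle$-lattice $X$ is projective over $Z$, then $\gamma$ has trace zero on $X$.
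\end{lemma}

\begin{proof}
Let $P$ be the Sylow $p$-subgroup of $\langle\gamma\rangle$. The only Jordan block for $\F_pP$ that is free over $Z$ is the block of size $|P|$. Hence $X/pX$ is projective over $P$, and so $X$ is projective over $\langle\gamma\rangle$. The character of a projective lattice vanishes on elements of order divisible by $p$.
\end{proof}

The second lemma takes the place of the theorem of Weiss on which Hertweck's proof rests. Its idea comes from Carlson's theorem that the variety of an indecomposable module is connected \cite{Ca}, together with Quillen's stratification \cite{Q}. We give a direct proof, using basic properties of Tate cohomology \cite[Chapter VI]{Br} and of Chern classes of representations \cite[Appendix]{At}.

\begin{lemma}\label{separate}
Let $\Gamma=G\times C$ with $C$ finite cyclic. Let $X$ be an indecomposable $\Z_p\Gamma$-lattice that is projective over $G$. If $Z$ and $Z'$ are nonconjugate subgroups of order $p$ in $\Gamma$, then $X$ is projective over $Z$ or over $Z'$.
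\end{lemma}

\begin{proof}
For $H\leq\Gamma$, consider the graded ring
\[
 E^*(H)=\widehat H^*(H,\End_{\Z_p}X)=\widehat{\mathrm{Ext}}{}^*_{\Z_pH}(X,X).
\]
Restriction maps are unital ring homomorphisms. So are the maps $\widehat H^*(H,\Z)\to E^*(H)$ induced by $\Z\to\End_{\Z_p}X$, and these commute with restriction. The ring $E^0(H)$ is $\End_{\Z_pH}X$ modulo the maps that factor through a projective module. It is zero exactly when $X$ is projective over $H$. The ring $E^0(\Gamma)$ is a finite quotient of the local ring $\End_{\Z_p\Gamma}X$, so each of its elements is invertible or nilpotent.

Since $C$ is cyclic, there is an exact sequence $0\to\Z_p\to\Z_pC\to\Z_pC\to\Z_p\to0$. Inflating it to $\Gamma$ and tensoring with $X$ gives an exact sequence
\[
 0\to X\to\mathrm{Ind}_G^\Gamma X\to\mathrm{Ind}_G^\Gamma X\to X\to0 .
\]
Both middle terms are projective. The class $\omega\in E^2(\Gamma)$ of this sequence is therefore a stable isomorphism $\Omega^2X\to X$, so it is invertible in $E^*(\Gamma)$.

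The Tate cohomology ring of a group of order $p$ with coefficients in $\Z$ is $\F_p[t,t^{-1}]$, where $t$ is the first Chern class of a faithful linear character. The regular representation of this group has total Chern class $\prod_{j=0}^{p-1}(1+jt)=1-t^{p-1}$.

Now consider the $\Gamma$-set $\Gamma/Z'$. Since $Z$ is not conjugate to $Z'$, it acts freely, with $a=|\Gamma:Z'|/p$ orbits. The group $Z'$ has a fixed point, so its number $b$ of free orbits is less than $a$. The total Chern class of the permutation representation $\mathbb C[\Gamma/Z']$ restricts to $(1-t^{p-1})^a$ on $Z$ and to $(1-t^{p-1})^b$ on $Z'$. Put $d=a(p-1)$. Then the $d$-th Chern class restricts to the invertible element $\pm t^d$ on $Z$ and to $0$ on $Z'$.

Let $\xi\in E^{2d}(\Gamma)$ be the image of this Chern class, and put $\theta=\xi\omega^{-d}\in E^0(\Gamma)$. The restriction of $\theta$ to $Z$ is invertible, and its restriction to $Z'$ is zero. If $\theta$ is nilpotent, it follows that $E^0(Z)=0$. If $\theta$ is invertible, it follows that $E^0(Z')=0$.
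\end{proof}

\section{A power formula and the proof of Theorem \ref{A}}

\begin{prop}\label{power}
Let $G$ be a finite group, let $u\in\V(\Z G)$ have order $n$, and let $p$ be a prime dividing $n$. Put $v=u^{n/p}$. There is an element $x\in G$ of order $p$ with the following properties.
\begin{enumerate}
\item We have $\eps_x(v)=1$, and $\eps_g(v)=0$ for $g\not\sim x$.
\item Let $N$ be a normal subgroup of $G$ such that $v$ maps to $1$ in $\Z[G/N]$, and let $S$ be the preimage in $G$ of a conjugacy class of $G/N$. For $y\in G$ put $S_y=\{g\in S:g^{n/p}\sim y\}$. Then
\[
 \eps_{S_y}(u)=\begin{cases}\eps_S(u)&\text{if }y\sim x,\\0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{prop}

Note that part (2) always applies with $S=N=G$.

\begin{proof}
Let $\Gamma=G\times\langle u\rangle$ act on $M=\Z_pG$ by $(g,w)\cdot m=wmg^{-1}$. This lattice is free over $G$. Computing traces in the basis $G$ shows that its character is $\chi(g,w)=|C_G(g)|\,\eps_g(w)$. Hence, for every union $B$ of conjugacy classes of $G$,
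\begin{equation}\label{avg}
 \frac1{|G|}\sum_{g\in B}\chi(g,w)=\eps_B(w).
\end{equation}

\emph{Step 1: splitting $M$.}
Let $Y$ be a set of representatives for the conjugacy classes of elements $y\in G$ with $y^p=1$, including $y=1$. Put $Z_y=\langle(y,v)\rangle$. A subgroup of order $p$ in $\Gamma$ either lies in $G$ or is conjugate to $Z_y$ for exactly one $y\in Y$.

Fix a decomposition of $M$ into indecomposable $\Z_p\Gamma$-lattices. Each summand is projective over $G$. By Lemma~\ref{separate}, it is nonprojective over at most one $Z_y$. Let $M_y$ be the sum of the summands that are nonprojective over $Z_y$, and let $M_*$ be the sum of those belonging to no $M_y$. Then
\[
 M=M_*\oplus\bigoplus_{y\in Y}M_y .
\]
The lattice $M_*$ is projective over every subgroup of order $p$. The lattice $M_y$ is projective over every such subgroup that is not conjugate to $Z_y$. Let $\chi_*$ and $\chi_y$ be their characters.

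\emph{Step 2: the characters of the summands.}
Let $w\in\{u,v\}$ and $m=|w|$, so that $w^{m/p}=v$. We claim that for all $g\in G$ and $y\in Y$,
\begin{equation}\label{split}
 \chi_y(g,w)=\begin{cases}\chi(g,w)&\text{if }g^{m/p}\sim y,\\0&\text{otherwise.}\end{cases}
\end{equation}
The element $\gamma=(g,w)$ has order divisible by $p$. Let $Z$ be the subgroup of order $p$ in $\langle\gamma\rangle$. By Lemma~\ref{vanish}, we have $\chi_*(\gamma)=0$, and $\chi_y(\gamma)=0$ unless $Z$ is conjugate to $Z_y$. So if $Z$ is conjugate to $Z_y$, then $\chi_y(\gamma)=\chi(\gamma)$. If $g^m\ne1$, then $\chi(\gamma)=0$ by (F2), and hence every $\chi_y(\gamma)$ is zero. If $g^m=1$, then $Z=\langle(g^{m/p},v)\rangle$, which is conjugate to $Z_y$ exactly when $g^{m/p}\sim y$. This proves \eqref{split}.

\emph{Step 3: proof of (1).}
The lattice $M^G$ is spanned by $\sum_{g\in G}g$, and $v$ acts trivially on it. So the rank of $M_y^G$ equals the trace of $v$ on it. By \eqref{split} and \eqref{avg},
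\[
 \operatorname{rank}M_y^G=\frac1{|G|}\sum_{g\in G}\chi_y(g,v)=\eps_y(v).
\]
Together with (F2), this shows that all partial augmentations of $v$ are nonnegative integers. Their sum is $1$, so exactly one is nonzero, say at $x\in Y$. By (F1), $x\ne1$.

\emph{Step 4: proof of (2).}
Let $y\in Y\setminus\{x\}$. By (1) and \eqref{split}, $\chi_y(g,v)=0$ for all $g\in G$. By hypothesis, $v$ acts trivially on $M^N\cong\Z_p[G/N]$. Hence
\[
 \operatorname{rank}M_y^N=\frac1{|N|}\sum_{h\in N}\chi_y(h,v)=0 .
\]
Thus $\sum_{h\in N}(h,1)$ annihilates $M_y$. Since $S$ is a union of cosets of $N$, we get $\sum_{g\in S}\chi_y(g,u)=0$. By \eqref{split} and \eqref{avg}, this says that $\eps_{S_y}(u)=0$. If $y\in G$ satisfies $y^p\neq1$, then $\eps_{S_y}(u)=0$ by (F2). The sets $S_y$ partition $S$ as $y$ runs over class representatives, so $\eps_{S_x}(u)=\eps_S(u)$.
\end{proof}

\begin{lemma}\label{thin}
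Every unit $u\in\V(\Z G)$ of thin order $n$ has property {\rm(H)}.
\end{lemma}

\begin{proof}
We may assume that $n>1$. For $d\mid n$, let $\sigma(d)$ be the sum of the coefficients of $u$ over $\{g:g^d=1\}$. By (F2), $\sigma(n)=1$. Proposition~\ref{power}(2), with $S=N=G$ and $y=1$, gives $\sigma(n/r)=0$ for every prime $r\mid n$.

Let $\mu$ be the sum of the coefficients of $u$ over the elements of order $n$. It suffices to show that $\mu\ne0$. If $n=p^a$, then $\mu=\sigma(n)-\sigma(n/p)=1$. If $n=p^aq$ with $a\geq1$, then
\[
 \mu=\sigma(n)-\sigma(n/p)-\sigma(n/q)+\sigma(p^{a-1})=1+\sigma(p^{a-1}).
\]
By (F4) and (F1), $\sigma(p^{a-1})\equiv\eps_1(u^{p^{a-1}})=0\pmod p$. Hence $\mu\equiv1\pmod p$.
\end{proof}

The next lemma extends the induction step of \cite{H1} from normal $p$-subgroups to arbitrary normal subgroups.

\begin{lemma}\label{lift}
Let $u\in\V(\Z G)$ have order $n$, let $L$ be a normal subgroup of $G$, and let the image $\bar u$ of $u$ in $\V(\Z[G/L])$ have order $\bar n$.
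\begin{enumerate}
\item Every prime divisor of $n/\bar n$ divides $|L|$.
\item If $n/\bar n$ is $1$ or a prime power and $\bar u$ has {\rm(H)}, then $u$ has {\rm(H)}.
\end{enumerate}
\end{lemma}

\begin{proof}
If a prime $p$ divides $n/\bar n$, then $v=u^{n/p}$ maps to $1$ in $\Z[G/L]$. So $\eps_L(v)=1$, and the element $x$ of Proposition~\ref{power} lies in $L$. This proves (1).

For (2), choose a class of elements of order $\bar n$ in $G/L$ at which $\bar u$ has nonzero partial augmentation. Its preimage $S$ satisfies $\eps_S(u)\ne0$, so there is $g\in S$ with $\eps_g(u)\neq0$. The order of any such $g$ is a multiple of $\bar n$, and it divides $n$ by (F2). If $n=\bar n$, we are done. If $n/\bar n>1$ is a power of $p$, then Proposition~\ref{power}(2) lets us choose $g$ in $S_x$. Then $n/|g|$ is a power of $p$ and $g^{n/p}\neq1$, so $|g|=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
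Let $1=N_0<\dots<N_t=N$ be part of a chief series of $G$, and let $u_i$ be the image of $u$ in $\V(\Z[G/N_i])$. By Lemma~\ref{thin}, $u_t$ has (H). By Lemma~\ref{lift}(1), each prime divisor of $|u_i|/|u_{i+1}|$ divides both $n$ and $|N_{i+1}/N_i|$. The group $N_{i+1}/N_i$ is a direct power of a composition factor of $N$, so there is at most one such prime. Lemma~\ref{lift}(2) now gives (H) for $u_{t-1},\dots,u_0=u$ in turn.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Part (1) follows from Lemma~\ref{thin}. For (2), apply Proposition~\ref{power}(1) to each nontrivial power of the unit, and then use (F3).

For (3), recall that the element orders of $\mathrm{PSL}_2(r)$ are the divisors of three pairwise coprime numbers: the characteristic and $(r\pm1)/\gcd(2,r-1)$. The element orders of $\mathrm{Sz}(r)$ are the divisors of the pairwise coprime numbers $4$, $r-1$ and $r\pm\sqrt{2r}+1$. Let $n>1$ be the order of a torsion unit of augmentation one. By (1), all prime divisors of $n$ divide the same number $m$ in the relevant list. By Lemma~\ref{thin}, every prime power dividing $n$ is an element order, and therefore divides $m$. Hence $n\mid m$.
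\end{proof}

\section{Proof of Theorem \ref{B}}

Let $n$ be a positive integer that is not thin, and let $T=\langle c\rangle$ be cyclic of order $n$. For a prime $\ell$, let $T_{\ell'}$ be the largest subgroup of $T$ of order prime to $\ell$.

We first prescribe the partial augmentations, then realize them over every $\Z_\ell$, and finally pass to $\Z$. This local--global strategy, including the use of the eigenvalue $1$ in the last step, follows Eisele and Margolis \cite{EM1}. The use of a regular embedding to fuse elements of equal order appears in \cite[\S2]{MR1}.

\subsection{The prescribed partial augmentations}

\begin{lemma}\label{virtual}
There are a function $\tau:T\to\Z T$ with $\tau(1)=1$, an integer $k\geq0$ and a homomorphism $\rho:T\to\mathrm{GL}_{1+nk}(\Z T)$ such that:
\begin{enumerate}
\item[(a)] for $t\ne1$, the coefficient of $1$ in $\tau(t)$ is zero;
\item[(b)] for all $t\in T$ and all primes $\ell$, the elements $\tau(t)$ and $t$ have the same image in $\Z[T/T_{\ell'}]$;
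\item[(c)] every generator of $T$ has coefficient zero in $\tau(c)$;
\item[(d)] $\tr\rho(t)=\tau(t)$ for $t\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a function $T\to\Z T$ a \emph{virtual trace} if it is the difference of the traces of two matrix representations of $T$ over the commutative ring $\Z T$. Direct sums and Kronecker products show that the virtual traces form a ring. This ring contains every group endomorphism of $T$. For $D\le T$, it also contains $|T:D|$ times the indicator function of $D$, which is the permutation character on $T/D$. Below, $[\,\cdot\,]$ is $1$ if the enclosed statement holds and $0$ otherwise.

\emph{Case 1: $n$ has at least three prime divisors.}
Write $T=T_1\times T_2\times T_3$ with nontrivial factors of pairwise coprime orders, and write $t=xyz$ accordingly. Choose integers $\alpha,\beta$ with $\alpha+\beta=1$ such that $|T_1|$ divides $\alpha$ and $|T_2|$ divides $\beta$. Put
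\[
 \tau(t)=xy+(z-1)\bigl(\alpha x+\beta y+\beta[y=1](x-1)+\alpha[x=1](y-1)\bigr).
\]
This is a virtual trace, by the divisibility conditions on $\alpha$ and $\beta$. If one of $x,y,z$ is $1$, then $\tau(t)=t$. Otherwise
\[
 \tau(t)=xy+\alpha xz+\beta yz-\alpha x-\beta y .
\]
This gives (a) and (c). The projections of $\tau(t)$ to $\Z T_1$, $\Z T_2$, $\Z T_3$ are $x$, $y$, $z$, which gives (b).

\emph{Case 2: $n=p^aq^b$ with $a,b\geq2$.}
Write $T=T_1\times T_2$ with $|T_1|=p^a$ and $|T_2|=q^b$, write $t=xy$, and choose $\alpha,\beta$ as before. Put
\[
 x^*=x^p+[x^p=1](x-1),\qquad y^*=y^q+[y^q=1](y-1).
\]
Thus $x^*=x$ if $x^p=1$, and $x^*=x^p$ otherwise. So $x^*=1$ exactly when $x=1$, and $x^*$ never generates $T_1$, because $a\geq2$. The analogous statements hold for $y^*$. Put
\[
 \tau(t)=x+y-1+\alpha(1-x^*)(1-y)+\beta(1-x)(1-y^*).
\]
This is a virtual trace, since $\alpha x^*$ and $\beta y^*$ are. If $x=1$ or $y=1$, then $\tau(t)=t$. Otherwise the coefficient of $1$ is $-1+\alpha+\beta=0$, and no generator of $T$ occurs. The projections of $\tau(t)$ to $\Z T_1$ and $\Z T_2$ are $x$ and $y$. So (a), (b) and (c) hold.

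In either case write $\tau=\tr\rho_+-\tr\rho_-$. Since $\tau(1)=1$, the degrees of $\rho_+$ and $\rho_-$ are $k+1$ and $k$ for some $k$. Let $\iota:T\to\mathrm{GL}_{n-1}(\Z)$ be the representation on the augmentation ideal of $\Z T$. It has trace $-1$ at every $t\neq1$. Then $\rho=\rho_+\oplus(\rho_-\otimes\iota)$ has degree $1+nk$ and satisfies (d).
\end{proof}

\subsection{The group}
By Dirichlet's theorem, there are two distinct primes $s_1,s_2$ such that each $s\in\{s_1,s_2\}$ satisfies
\begin{equation}\label{large}
 s\equiv1\pmod n,\qquad n2^{1-s}\leq 1/s,\qquad nk\bigl((1-1/s)^{-2}-1\bigr)<1 .
\end{equation}
For each such $s$, let $W_s$ be a cyclic group of order $s$ on which $T$ acts faithfully. Let $\zeta_s$ be a primitive $s$-th root of unity. It acts by multiplication on the additive group $A_s=\Z[\zeta_s]/n\Z[\zeta_s]\cong(\Z/n)^{s-1}$. Put
\[
 K=\bigl((W_{s_1}\times W_{s_2})\rtimes T\bigr)\times
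 \bigl(A_{s_1}\rtimes\langle\zeta_{s_1}\rangle\bigr)\times
 \bigl(A_{s_2}\rtimes\langle\zeta_{s_2}\rangle\bigr).
\]
Let $G$ be the symmetric group on the set $K$, and embed $K$ in $G$ by the regular action. Elements of $K$ of equal order have the same cycle type, so they are conjugate in $G$. Recall that $\Q$ and all the fields $\F_\ell$ are splitting fields for symmetric groups.

\subsection{Local units}
Fix a prime $\ell$ and choose $s\in\{s_1,s_2\}$ with $s\neq\ell$. Write $W=W_s$ and $T'=T_{\ell'}$. The idempotents
\[
 f=\frac1s\sum_{w\in W}w,\qquad e=\frac1{|T'|}\sum_{t\in T'}t
\]
of $\Z_\ell G$ commute with each other and with $T$. The group $WT$ is a Frobenius group, so for $1\ne t\in T$ every element of $Wt$ is conjugate to $t$.

\begin{lemma}\label{room}
Let $V$ be a finite-dimensional $\F_\ell G$-module. Then $n$ divides $\dim(1-f)V$, and
\[
 nk\dim f(1-e)V\leq\dim(1-f)V,
\]
with equality only if $V=feV$.
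\end{lemma}

\begin{proof}
Over $\overline{\F}_\ell$, the space $(1-f)V$ is the sum of the eigenspaces for the nontrivial characters of $W$. The group $T$ permutes these characters freely, which proves the divisibility.

Let $\varphi$ be the Brauer character of $V$. For $g\in K$ of order $j$ prime to $\ell$, put $\delta(j)=\varphi(1)-\varphi(g)$. This depends only on $j$. It is real because $g\sim g^{-1}$, and hence it is nonnegative. For a subgroup $H\leq K$ of order prime to $\ell$, put
\[
 \kappa(H)=\dim V-\dim V^H=\frac1{|H|}\sum_{h\in H}\delta(|h|).
\]
With $\eta=1-1/s$, we have $\kappa(W)=\eta\,\delta(s)$.

Let $j$ divide $|T'|$, and let $A\cong(\Z/j)^{s-1}$ be the $j$-torsion subgroup of $A_s$. Every element of $A\langle\zeta_s\rangle$ outside $A$ has order $s$, because $1+\zeta+\dots+\zeta^{s-1}=0$ for every primitive $s$-th root of unity $\zeta$. Hence
\[
 \kappa(A)\leq\kappa(A\langle\zeta_s\rangle)=\tfrac1s\kappa(A)+\eta\,\delta(s),
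\]
which gives $\kappa(A)\leq\delta(s)$. The proportion of elements of order $j$ in $A$ is
\[
 \prod_{r\mid j,\ r\text{ prime}}(1-r^{1-s})\geq1-n2^{1-s}\geq\eta .
\]
Therefore $\eta\,\delta(j)\leq\kappa(A)\leq\delta(s)$.

Each element of $WT'$ has order $s$ or order dividing $|T'|$. It follows that $\kappa(WT')\leq\eta^{-1}\delta(s)=\eta^{-2}\kappa(W)$. Thus
\[
 \dim f(1-e)V=\kappa(WT')-\kappa(W)\leq(\eta^{-2}-1)\dim(1-f)V .
\]
If $(1-f)V\ne0$, then \eqref{large} gives the asserted inequality strictly. If $(1-f)V=0$, then also $f(1-e)V=0$, and so $V=feV$.
\end{proof}

\begin{lemma}\label{local}
For every prime $\ell$ there is $u_\ell\in\Z_\ell G$ with $u_\ell^n=1$ such that $\chi(u_\ell^j)=\chi(\tau(c^j))$ for all $j$ and all irreducible characters $\chi$ of $G$. If $\ell\nmid n$, then $u_\ell$ has the eigenvalue $1$ on every simple $\Q_\ell G$-module.
\end{lemma}

\begin{proof}
Put $\Lambda=\Z_\ell G$. Let $i\in\Lambda$ be an idempotent and $V$ a simple $\F_\ell G$-module. The projective cover of $V$ occurs in the left module $\Lambda i$ with multiplicity $\dim iV$. By Lemma~\ref{room}, there is therefore a projective module $P$ with $\Lambda(1-f)\cong(\Lambda f(1-e))^{nk}\oplus P^n$. Consequently
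\begin{equation}\label{free}
 \Lambda\cong\Lambda fe\ \oplus\ \bigl(\Lambda f(1-e)\bigr)^{1+nk}\ \oplus\ P^n .
\end{equation}
Let $c$ act on the first summand by right multiplication by $c$. Let it act on the second, viewed as a module of row vectors, by right multiplication by $\rho(c)$. Let it act on the third by permuting the $n$ copies of $P$ cyclically. This defines an automorphism of the left module $\Lambda$ whose $n$-th power is the identity. It is therefore right multiplication by some $u_\ell\in\Lambda$ with $u_\ell^n=1$.

Let $U$ be a simple $\Q_\ell G$-module with character $\chi$. Applying $\Hom_\Lambda(-,U)$ to \eqref{free} gives
\begin{equation}\label{U}
 U\cong feU\ \oplus\ \bigl(f(1-e)U\bigr)^{1+nk}\ \oplus\ \Hom_\Lambda(P,U)^n .
\end{equation}
The action of $u_\ell$ on the left corresponds to the actions of $c$, $\rho(c)$ and a cyclic shift on the three summands. For $t=c^j\neq1$, Lemma~\ref{virtual}(d) gives
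\[
 \chi(u_\ell^j)=\chi(fet)+\chi\bigl(f(1-e)\tau(t)\bigr).
\]
By Lemma~\ref{virtual}(b), $et=e\tau(t)$, so the right side equals $\chi(f\tau(t))$. For $1\neq t'\in T$ we have $\chi(ft')=\chi(t')$, because all elements of $Wt'$ are conjugate. By Lemma~\ref{virtual}(a), it follows that $\chi(f\tau(t))=\chi(\tau(t))$. For $t=1$, the required identity follows from $\tau(1)=1$.

Finally, suppose that $\ell\nmid n$, so that $T'=T$. If $\Hom_\Lambda(P,U)\ne0$, the cyclic shift has a nonzero fixed vector. Otherwise, comparing dimensions in \eqref{U} gives $\dim(1-f)U=nk\dim f(1-e)U$. Reducing a $G$-stable lattice in $U$ modulo $\ell$ preserves the ranks of idempotents. So the equality case of Lemma~\ref{room} gives $U=feU$. Then $c$ acts trivially on $U$, and by \eqref{U} so does $u_\ell$.
\end{proof}

\subsection{The global unit}
Identify $\Q G$ with $\prod_\chi M_{\chi(1)}(\Q)$. By Lemma~\ref{local}, each function $t\mapsto\chi(\tau(t))$ is a character of $T$ of degree $\chi(1)$ that contains the trivial character. It has rational values and $T$ is cyclic, so it is afforded by a representation over $\Q$. Hence there is $v\in\Q G$ with $v^n=1$ and
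\[
 \chi(v^j)=\chi(\tau(c^j))\quad\text{for all $\chi$ and $j$},
\]
and $v$ has the eigenvalue $1$ in every matrix component.

Representations of $T$ over $\Q_\ell$ with equal characters are equivalent. So $v$ is conjugate to $u_\ell$ in $\Q_\ell G$, and we can choose $a_\ell\in(\Q_\ell G)^\times$ with
\[
 a_\ell^{-1}va_\ell\in\Z_\ell G .
\]
For all but finitely many $\ell$ we have $v\in\Z_\ell G$, and for these we take $a_\ell=1$.

In each matrix component, the fixed space of $v$ is nonzero and has a $v$-invariant complement. So the centralizer of $v$ in $(\Q_\ell G)^\times$ contains elements with any prescribed nonzero determinants in the components. Multiplying $a_\ell$ on the left by such an element, we may assume that $a_\ell\in\mathbf S(\Q_\ell)$, where $\mathbf S=\prod_\chi\mathrm{SL}_{\chi(1)}$.

The subgroup $O_\ell=\mathbf S(\Q_\ell)\cap(\Z_\ell G)^\times$ is open in $\mathbf S(\Q_\ell)$. It equals $\mathbf S(\Z_\ell)$ for almost all $\ell$, since any two $\Z$-orders in $\Q G$ agree at almost all primes. The strong approximation theorem says that $\mathrm{SL}_d(\Q)$ is dense in the group of finite adelic points of $\mathrm{SL}_d$ \cite[Theorem 7.12]{PR}. So there is $a\in\mathbf S(\Q)$ with $a\in a_\ell O_\ell$ for every $\ell$.

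Put $u=a^{-1}va$. This element lies in $\Q G$ and in every $\Z_\ell G$, hence in $\Z G$, and $u^n=1$. For each $j$, all irreducible characters agree on $u^j$ and $\tau(c^j)$. So these two elements have the same partial augmentations. By Lemma~\ref{virtual}(b), $u$ has augmentation one. By Lemma~\ref{virtual}(a), $\eps_1(u^j)=0$ for $0<j<n$, so $u$ has order exactly $n$. By Lemma~\ref{virtual}(c), $\eps_g(u)=0$ whenever $|g|=n$. This proves Theorem~\ref{B}.\qed

\begin{proof}[Proof of Corollary~\ref{D}]
Take $G$ and $u$ from Theorem~\ref{B} with $n=30$, and let $H\geq G$ be any finite group. Each conjugacy class of $H$ meets $G$ in a union of conjugacy classes of $G$. So the partial augmentations of $u$ in $\Z H$ also vanish at all elements of order $30$. Conjugation in $\Q H$ preserves orders and partial augmentations. Hence $u$ is not conjugate in $\Q H$ to any element of $H$. Finally, $G$ embeds in every sufficiently large symmetric or alternating group.
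\end{proof}

\end{document}
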